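\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Bt}{\mathcal{B}}
\newcommand{\Ct}{\mathcal{C}}
\newcommand{\Dt}{\mathcal{D}}
\newcommand{\Nt}{\mathcal{N}}
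\newcommand{\Rt}{\mathcal{R}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Vt}{\mathcal{V}}
\newcommand{\Yt}{\mathcal{Y}}
\newcommand{\Zt}{\mathcal{Z}}
\newcommand{\sub}{\sqsubseteq}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator*{\Ave}{Ave}

\begin{document}
\title[Complemented subspaces and unique unconditional bases]{Complemented subspaces of Banach spaces with a unique unconditional basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain, Casazza, Lindenstrauss and Tzafriri set out in 1985 to classify the Banach spaces whose unconditional basis is unique up to equivalence and permutation, and asked what this property implies for complemented subspaces and spreading models. We prove that a Banach space with an unconditional basis is isomorphic to a complemented subspace of a space with a unique unconditional basis if and only if it is not isomorphic to Pe{\l}czy\'nski's universal space. The larger space can be taken isomorphic to its square, and reflexive if the given one is. In particular, one reflexive space with a unique unconditional basis contains complemented copies of $\ell_p$ and $L_p$ for all $1<p<\infty$. As by-products, we obtain a space with a unique unconditional basis that has every subsymmetric sequence as a spreading model, and we show that the class of spaces with a unique unconditional basis is not analytic.
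\end{abstract}
\maketitle

\section{Introduction}\noindent
A Banach space is said to have a unique unconditional basis if it has a normalized unconditional basis and any two such bases become equivalent after a permutation. When no permutation is allowed, the only infinite-dimensional examples are $c_0$, $\ell_1$ and $\ell_2$ (see \cite{LinPel,LinZip}). Permutations bring in the finite direct sums of these three spaces \cite{EdWo}. Bourgain, Casazza, Lindenstrauss and Tzafriri \cite{BCLT} added $c_0(\ell_1)$, $c_0(\ell_2)$, $\ell_1(c_0)$, $\ell_1(\ell_2)$ and the $2$-convexified Tsirelson space to the list, with the aim of describing the whole class.

These examples suggest that a member of the class has to be assembled from very special pieces, and two problems in \cite{BCLT} make this expectation precise. The first asks whether uniqueness passes to complemented subspaces with an unconditional basis. Casazza and Kalton \cite{CasKal} showed that it does not, by means of a space close to $\ell_1$. The second, Problem~11.6, asks whether $c_0$, $\ell_1$ and $\ell_2$ are the only possible spreading models. It was recently answered in the negative by Albiac and Ansorena \cite{AA}, who proved that the $p$-convexifications of Gowers' space \cite{Gowers} have a unique unconditional basis. Their proof rests on the fact that every operator on these spaces is diagonal plus strictly singular. For the same reason, every infinite-dimensional complemented subspace of these spaces has a unique unconditional basis and fails to be isomorphic to its square.

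The two counterexamples leave open the question that lies behind both problems, namely, which spaces can be complemented in a space with a unique unconditional basis. We know of no earlier example containing a complemented copy of $\ell_p$ for some $p\notin\{1,2\}$, and there is reason to doubt that one exists. If $\ell_p$ is complemented in $\YY$, then $\YY\simeq\YY\oplus\ell_p$, so any unconditional basis of $\ell_p$ can be appended to a basis of $\YY$. Uniqueness then forces all the unconditional bases of $\ell_p$ to occur as subbases of every unconditional basis of $\YY$.

In this article we answer the question for all spaces with an unconditional basis. \emph{Such a space is isomorphic to a complemented subspace of a space with a unique unconditional basis if and only if it is not isomorphic to Pe{\l}czy\'nski's universal space.} The larger space can be chosen isomorphic to its square, and reflexive if the given space is reflexive (Theorem~\ref{thm:main}). Thus the two problems from \cite{BCLT} fail as badly as they possibly can, even among spaces isomorphic to their squares. Our methods also show that the class which \cite{BCLT} sought to describe is not analytic.

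The spaces we construct have many operators, and uniqueness comes from absorption. Starting from the given space $\XX_1$, we build spaces $\XX_2,\XX_3,\dots$ such that the basis of $\XX_{n+1}$ contains every complemented unconditional basic sequence of $\XX_n$, and still does so after we remove any part of it that fits inside $\XX_n$. This is possible precisely because $\XX_1$ is not universal. We then join the spaces $\XX_n$ with a norm so rigid that a change of basis can only alter a part that fits inside one of them. What remains absorbs both the part removed and its replacement.

Several ingredients are adapted from earlier work. The tree spaces we use are the $\ell_2$ Baire sums of Argyros and Dodos \cite{ArDo}, who also combined them with interpolation to obtain reflexive amalgams. Their use for excluding universality goes back to Bourgain \cite{Bourgain} and Bossard \cite{Bossard}. The rigid norm is a vector-valued relative of Gowers' space. It relies on ideas of Maurey and Rosenthal \cite{MR}, Schlumprecht \cite{Schlumprecht}, and Gowers and Maurey \cite{GM93,GM97}, in the formalism of \cite{ArTo}. Comparing two bases through the large entries of their transition matrix is the standard technique of the subject \cite{BCLT,CasKal}, and its combination with a rigid norm comes from \cite{AA}.

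Section~\ref{sect:prelim} fixes the terminology and introduces a weak form of complementation for bases. In Section~\ref{sect:chain} we build the spaces $\XX_n$, and in Section~\ref{sect:rigid} the norm that joins them. The main results are proved in Section~\ref{sect:main}, and Section~\ref{sect:open} lists some questions that they raise.

\section{Terminology and preparatory results}\label{sect:prelim}\noindent
Scalars may be real or complex. We write $\XX\simeq\YY$ if the Banach spaces $\XX$ and $\YY$ are isomorphic, and $\XX\trianglelefteq\YY$ if $\XX$ is isomorphic to a complemented subspace of $\YY$.

The word \emph{basis} will always mean a semi-normalized unconditional basis, indexed by a finite or countable set. If $\Bt=(b_i)_{i\in I}$ is a basis, $[\Bt]$ is the space it spans and $(b_i^*)_{i\in I}$ is its dual family. For $A\subseteq I$ we put $\Bt_A=(b_i)_{i\in A}$, and we denote by $S_A[\Bt]$, or just $S_A$, the coordinate projection onto $[\Bt_A]$. A \emph{multiplier} of $\Bt$ is an operator of the form $b_i\mapsto\lambda_ib_i$ with $(\lambda_i)$ bounded. We write $\Bt\sim\Ct$ if the bases $\Bt$ and $\Ct$ are equivalent after a permutation, and $\Bt\sub\Ct$ if $\Bt\sim\Ct_A$ for some $A$. The natural basis of $[\Bt]\oplus[\Ct]$ is $\Bt\oplus\Ct$, and $\Bt^2=\Bt\oplus\Bt$. A space has a \emph{unique unconditional basis} if it has a basis and $\Bt\sim\Ct$ for any two of its bases.

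By a \emph{lattice} over a countable set $\Nt$ we mean a Banach space of scalar families on $\Nt$ whose unit vectors form a normalized $1$-unconditional basis. Every basis is equivalent to the unit vector basis of a lattice, and in relations between bases a lattice will stand for its unit vector basis. The restriction of a lattice $\KK$ to $A\subseteq\Nt$ is $\KK[A]$.

Given a second lattice $\LL$, we denote by $\KK(\LL)$ the lattice of all families $(x_t)_{t\in\Nt}$ in $\LL$ with $(\norm{x_t})_{t\in\Nt}\in\KK$. It is reflexive if $\KK$ and $\LL$ are. For $A\subseteq\Nt$, the projection of $\KK(\LL)$ onto the summands indexed by $A$ is $P_A$, and $P_t=P_{\{t\}}$.

\begin{lemma}\label{lem:split}
If the index set of $\KK(\LL)$ is the union of $A$ and $B$, then $\KK\sub\KK(\LL)[A]$ or $\LL\sub\KK(\LL)[B]$.
\end{lemma}

\begin{proof}
Either $B$ contains all the indices of some summand, or we can pick an element of $A$ in each summand.
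\end{proof}

The Schr\"oder--Bernstein principle for unconditional bases \cite{Wojtowicz} states that $\Bt\sub\Ct\sub\Bt$ implies $\Bt\sim\Ct$. We use it in the following form.

\begin{lemma}\label{lem:absorb}
If $\Ct\sub\Zt\sub\Bt$ and $\Zt^2\sim\Zt$, then $\Bt\oplus\Ct\sim\Bt$.
\end{lemma}

\begin{proof}
We have $\Zt\sub\Zt\oplus\Ct\sub\Zt^2\sim\Zt$, so $\Zt\oplus\Ct\sim\Zt$. Now write $\Bt\sim\Bt'\oplus\Zt$.
\end{proof}

The next lemma is also well known (cf.\ \cite[Proposition 1.c.8]{LT1}).

\begin{lemma}\label{lem:diag}
Let $\Bt$ and $\Ct$ be bases and $T\colon[\Bt]\to[\Ct]$ be a bounded operator. Let $(A_i)$ and $(B_i)$ be sequences of pairwise disjoint sets of indices of $\Bt$ and $\Ct$, respectively. Then $\sum_iS_{B_i}[\Ct]\,T\,S_{A_i}[\Bt]$ converges pointwise to a bounded operator.
\end{lemma}

\begin{proof}
Each partial sum is the average over all choices of signs of the operators $(\sum\varepsilon_iS_{B_i})T(\sum\varepsilon_iS_{A_i})$. Hence the partial sums are uniformly bounded. They plainly converge on each vector of $\Bt$.
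\end{proof}

\subsection{Uniqueness of unconditional basis and the universal space}
Pe{\l}czy\'nski \cite{Pel} constructed a lattice $\UU$ over $\NN$ such that $\Bt\sub\UU$ for every basis $\Bt$. We call a Banach space $\XX$ \emph{universal} if $\UU\trianglelefteq\XX$. Every universal space with an unconditional basis is isomorphic to $\UU$ (see \cite[Theorem 2.d.10]{LT1}). Note that a universal space contains $\ell_1$, so reflexive spaces are not universal.

\begin{proposition}\label{prop:necessary}
A space with a unique unconditional basis is not universal.
\end{proposition}

\begin{proof}
Such a space would be isomorphic to $\UU$. By Lindenstrauss' theorem \cite[Theorem 3.b.1]{LT1}, $\UU$ is complemented in a space with a symmetric basis, and this space is again isomorphic to $\UU$. A symmetric basis cannot have both $c_0$ and $\ell_1$ as subbases, whereas the unit vector basis of $\UU$ does.
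\end{proof}

\begin{question}\label{qt:main}
Is this the only obstruction? That is, is every non-universal space with an unconditional basis complemented in a space with a unique unconditional basis?
\end{question}

\subsection{Diagonal factorization of bases}
The information that we shall extract from a change of basis concerns only the diagonals of certain operators. The following notion is tailored to it.

\begin{definition}
A basis $\Bt=(b_i)_{i\in I}$ \emph{factors diagonally} through a Banach space $\XX$, written $\Bt\prec\XX$, if there are bounded operators $J\colon[\Bt]\to\XX$ and $Q\colon\XX\to[\Bt]$ with $\inf_i\abs{b_i^*(QJb_i)}>0$.
\end{definition}

Composing $Q$ with a multiplier, we can always arrange that $b_i^*(QJb_i)=1$ for all $i$. Clearly, $[\Bt]\trianglelefteq\XX$ implies $\Bt\prec\XX$, and $\Bt'\sub\Bt\prec\XX\trianglelefteq\XX'$ implies $\Bt'\prec\XX'$.

\begin{lemma}\label{lem:universal}
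For a lattice $\KK$ over $\Nt$ the following are equivalent.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\KK$ is universal.
\item $\UU\prec\KK(\ell_2)$.
\item For every basis $\Bt=(b_i)_{i\in I}$ there are pairwise disjoint finite sets $\Delta_i\subseteq\Nt$, and nonnegative $y_i\in\KK$ and $f_i\in\KK^*$ supported on $\Delta_i$, such that $f_i(y_i)=1$ and the operators
\[
J\colon[\Bt]\to\KK,\quad Jb_i=y_i,\qquad Q\colon\KK\to[\Bt],\quad Qx=\sum_if_i(x)b_i,
\]
are bounded.
\end{enumerate}
In particular, $\KK$ is universal whenever $\UU\prec\KK$ or $\KK(\ell_2)$ is universal.
\end{lemma}

\begin{proof}
Only the implication from (b) to (c) needs proof. We may assume that $I=\NN$ and that $\Bt$ is the unit vector basis of a lattice $\BB$. Let $(b_{i,l})$ be the unit vector basis of $\BB(c_0)$. By (b), it factors diagonally through $\KK(\ell_2)$, say by means of $J_0$ and $Q_0$ with $b_{i,l}^*(Q_0J_0b_{i,l})=1$.

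Every operator from $c_0$ to $\ell_2$ is compact, so $\lim_l\norm{P_tJ_0b_{i,l}}=0$ for all $i$ and $t$. We can therefore choose, recursively, integers $l(i)$ and pairwise disjoint finite sets $\Delta_i\subseteq\Nt$ such that
\[
Y_i=P_{\Delta_i}J_0b_{i,l(i)}\quad\text{and}\quad F_i=b_{i,l(i)}^*\circ Q_0P_{\Delta_i}
\]
satisfy $\abs{F_i(Y_i)}\ge1/2$. The sequence $(b_{i,l(i)})_i$ is equivalent to $\Bt$. So, by Lemma~\ref{lem:diag}, the maps $b_i\mapsto Y_i$ and $z\mapsto\sum_iF_i(z)b_i$ are bounded.

Put $y_i=(\norm{P_tY_i})_t$ and $f_i=(\norm{F_i\circ P_t})_t$. Then $f_i(y_i)\ge1/2$, and $(y_i)$ is isometrically equivalent to $(Y_i)$. Choose unit vectors $\zeta_t\in\ell_2$ such that, for $t\in\Delta_i$, the restriction of $F_i$ to the $t$-th summand takes the value $f_i(t)$ at $\zeta_t$. The isometric embedding $x\mapsto z=(x(t)\zeta_t)_t$ of $\KK$ into $\KK(\ell_2)$ satisfies $F_i(z)=f_i(x)$. Hence $J$ and $Q$ are bounded, and it only remains to divide $f_i$ by $f_i(y_i)$.
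\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\KK$ be a lattice and $\Bt\prec\KK$. If $\KK$ is non-universal (resp., reflexive), so is $[\Bt]$.
\end{lemma}

\begin{proof}
Assume that $\Bt$ is the unit vector basis of a lattice over $I$, and pick $J$ and $Q$ with $b_i^*(QJb_i)=1$ for all $i$. Let $M_\varepsilon$ be the multiplier of $\Bt$ given by $\varepsilon\in\Omega=\{-1,1\}^I$. Then
\begin{equation}\label{eq:average}
\int_\Omega M_\varepsilon QJM_\varepsilon b\,d\varepsilon=b,\quad b\in[\Bt].
\end{equation}
Thus the identity of $[\Bt]$ factors through $L_2(\Omega;\KK)$, which is reflexive if $\KK$ is.

Suppose that $[\Bt]$ is universal. Let $(\Delta_n,y_n,f_n)$ be given by Lemma~\ref{lem:universal}(c) for the unit vector basis of $\UU$. The number $f_n(M_\varepsilon QJM_\varepsilon y_n)$ depends only on the signs indexed by $\Delta_n$, and its mean is $1$ by \eqref{eq:average}. So a single $\varepsilon$ makes all these numbers at least $1$ in modulus. This shows that $\UU\prec\KK$, whence $\KK$ is universal.
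\end{proof}

We regard the subsets of a countable set $I$ as points of the Cantor space $\{0,1\}^I$. Our reference for analytic sets is \cite{Kechris}.

\begin{lemma}\label{lem:analytic}
If $\Bt=(b_i)_{i\in I}$ is a basis and $\XX$ is separable, then $\{A\subseteq I\colon\Bt_A\prec\XX\}$ is analytic.
\end{lemma}

\begin{proof}
We have $\Bt_A\prec\XX$ if and only if, for some $m\in\NN$, there are $J\colon[\Bt]\to\XX$ and $Q\colon\XX\to[\Bt]$ of norm at most $m$ with $b_i^*(QJb_i)=1$ for all $i\in A$. The two balls of operators are Polish spaces in the strong operator topology, and the condition on $(A,J,Q)$ is closed.
\end{proof}

\section{Enlargements of non-universal lattices}\label{sect:chain}\noindent
We shall enlarge a lattice in two ways, and we must check that neither produces a universal space. Both verifications use the same criterion.

\begin{lemma}\label{lem:ultra}
Let $\KK$ be a universal lattice over $\Nt$. There are a bounded family $(y_i)_{i\in I}$ in $\KK$ and an ultrafilter $\mathfrak p$ on $I$ with the following property. Suppose that, for each $k\in\NN$, $I_k\in\mathfrak p$ and $A_k$ is a finite union of sets $A\subseteq\Nt$ with $\KK[A]$ non-universal. Then there are $i_k\in I_k$ such that $(y_{i_k}-S_{A_k}y_{i_k})_{k=1}^\infty$ is not weakly null.
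\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:universal}(c) to the unit vector basis $\Bt=(b_i)_{i\in I}$ of $\ell_1(\UU)$, and let $y_i$, $f_i$ and $Q$ be as there. Call $I'\subseteq I$ \emph{thin} if $\UU\not\sub\Bt_{I'}$. Since $\UU(\UU)\sub\UU$, Lemma~\ref{lem:split} shows that the union of two thin sets is thin. Hence $I$ is not covered by finitely many thin sets together with finitely many summands of $\ell_1(\UU)$. Let $\mathfrak p$ be an ultrafilter on $I$ that contains no thin set and no summand.

Suppose that $\KK[A]$ is non-universal and $\delta>0$. The set $I'=\{i\colon f_i(S_Ay_i)\ge\delta\}$ satisfies $\Bt_{I'}\prec\KK[A]$, so it is thin by Lemma~\ref{lem:universal}. Thus $\lim_{\mathfrak p}f_i(S_Ay_i)=0$. By positivity, the same is true for finite unions of such sets $A$.

We can now pick $i_k\in I_k$, lying in pairwise different summands, with $f_{i_k}(S_{A_k}y_{i_k})\le1/2$. The functional $\phi=\sum_kb_{i_k}^*$ is bounded on $\ell_1(\UU)$, and $\phi(Q(y_{i_k}-S_{A_k}y_{i_k}))\ge1/2$ for all $k$.
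\end{proof}

\begin{proposition}\label{prop:sum}
If $\WW$ is a reflexive lattice and $\ZZ$ is a non-universal lattice, then $\WW(\ZZ)$ is non-universal.
\end{proposition}

\begin{proof}
Let $A_k$ be the set of indices of the first $k$ summands. The basis of $\WW$ is shrinking, so a bounded sequence whose $k$-th term vanishes on $A_k$ is weakly null. Now apply Lemma~\ref{lem:ultra}.
\end{proof}

\subsection{Tree lattices}
A \emph{tree} will be a set $\Tt$ of nonempty finite sequences in a countable set which is closed under taking nonempty initial segments. We order it by extension. A \emph{branch} is a maximal chain, and $V_t$ is the set of extensions of $t$, including $t$ itself. Two sets are \emph{incomparable} if no node of one is comparable with a node of the other.

Let $\lambda\colon\Tt\to\NN$ be strictly increasing along chains, and let $(u_n)$ be the unit vector basis of $\UU$. The \emph{tree lattice} $\EE(\Tt,\lambda)$ is the lattice over $\Tt$ with norm
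\[
\norm{y}=\sup\Bigl(\sum_i\Bigl\lVert\sum_{t\in C_i}y(t)u_{\lambda(t)}\Bigr\rVert_\UU^2\Bigr)^{1/2},
\]
where the supremum is taken over finite families $(C_i)$ of pairwise incomparable chains. Its restriction to a branch $\beta$ is a copy of $\UU[\lambda(\beta)]$. Moreover,
\begin{equation}\label{eq:super}
\sum_i\norm{S_{B_i}y}^2\le\norm{y}^2\quad\text{for pairwise incomparable sets }B_i.
\end{equation}
The following fact is due to Argyros and Dodos \cite{ArDo}. We include a short proof.

\begin{lemma}\label{lem:weaknull}
Let $(z_k)$ be a bounded sequence in $\EE=\EE(\Tt,\lambda)$. If $\lim_k\norm{S_\beta z_k}=0$ for every branch $\beta$, then $(z_k)$ is weakly null.
\end{lemma}

\begin{proof}
Let $\Phi$ be the set of functionals $\sum_{i=1}^\infty a_if_i$, where $a_1\ge a_2\ge\dots\ge0$, $\sum a_i^2\le1$, and the $f_i$ belong to the unit ball of $\EE^*$ and are supported on pairwise incomparable chains. These series converge in norm, and $\Phi$ is a norming subset of the unit ball of $\EE^*$.

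The set $\Phi$ is weak* compact. Indeed, given a sequence in $\Phi$, pass to a subsequence along which each $a_i$ converges and each $f_i$ converges coordinatewise. The limits of the $f_i$ are again supported on pairwise incomparable chains. The terms with $i>r$ contribute at most $r^{-1/2}$ to any coordinate, so the subsequence converges coordinatewise to an element of $\Phi$.

Thus $\EE$ embeds isometrically into $C(\Phi)$. By assumption $(z_k)$ tends to zero at every point of $\Phi$, and the dominated convergence theorem ends the proof.
\end{proof}

\begin{proposition}\label{prop:amalgam}
Let $\mathfrak A$ be a nonempty analytic family of infinite subsets of $\NN$. Suppose that $\UU[M]$ is non-universal (resp., reflexive) for every $M\in\mathfrak A$. Then there is a non-universal (resp., reflexive) lattice $\ZZ$ with $\UU[M]\sub\ZZ$ for all $M\in\mathfrak A$.
\end{proposition}

\begin{proof}
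Identify each $M$ with its increasing enumeration. Since $\mathfrak A$ is analytic, there is a tree $\Tt$ of sequences in $\NN\times\NN$, all of whose branches are infinite, such that the first coordinates of the branches are exactly the members of $\mathfrak A$ (see \cite[Section 25.A]{Kechris}). Let $\lambda(t)$ be the first coordinate of the last term of $t$, and put $\EE=\EE(\Tt,\lambda)$. The restrictions of $\EE$ to the branches are the lattices $\UU[M]$, $M\in\mathfrak A$.

In the first case we take $\ZZ=\EE$. Assume that $\EE$ is universal, and let $(y_i)$ and $\mathfrak p$ be as in Lemma~\ref{lem:ultra}. Put
\[
\rho(t)=\lim_{\mathfrak p}\norm{S_{V_t}y_i}^2,\quad t\in\Tt.
\]
Finitely many distinct branches contain pairwise incomparable nodes. Hence, by \eqref{eq:super}, the set $\Gamma$ of branches $\beta$ with $\inf_{t\in\beta}\rho(t)>0$ is countable. Enumerate $\Tt$ and $\Gamma$. Let $A_k$ consist of the first $k$ nodes together with the first $k$ members of $\Gamma$. Let $I_k\in\mathfrak p$ be the set of $i$ such that $\norm{S_{V_t}y_i}^2\le\rho(t)+1/k$ for each of the first $k$ nodes $t$.

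Choose any $i_k\in I_k$ and put $z_k=y_{i_k}-S_{A_k}y_{i_k}$. If $\beta\in\Gamma$, then $S_\beta z_k=0$ for large $k$. If $\beta\notin\Gamma$, then $\limsup_k\norm{S_\beta z_k}^2\le\rho(t)$ for every $t\in\beta$, so $\lim_k\norm{S_\beta z_k}=0$. By Lemma~\ref{lem:weaknull}, $(z_k)$ is weakly null, against Lemma~\ref{lem:ultra}.

In the reflexive case, we first check that the union of the unit balls of the spaces $\EE[\beta]$ is relatively weakly compact. Let $z_k$ belong to the unit ball of $\EE[\beta_k]$. Passing to a subsequence, we may assume that the sets $\beta_k$ converge pointwise to a set $C$, which is a possibly empty chain, and that $(S_Cz_k)$ converges weakly. If a branch $\beta$ is not contained in $C$, its first node outside $C$ eventually lies outside $\beta_k$. So every branch $\beta$ satisfies $\beta\cap\beta_k\subseteq C$ for large $k$. By Lemma~\ref{lem:weaknull}, $(z_k-S_Cz_k)$ is weakly null, and therefore $(z_k)$ converges weakly.

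By Krein's theorem, the closed convex hull $H$ of that union is weakly compact. Let $\norm{\cdot}_n$ be the gauge of $2^nH+2^{-n}B_\EE$. By \cite{DFJP}, the space of all $y\in\EE$ with $(\sum_n\norm{y}_n^2)^{1/2}<\infty$ is reflexive, embeds continuously into $\EE$, and contains $H$ in its unit ball. Its norm is invariant under unimodular multipliers, and on the branches it is uniformly equivalent to the norm of $\EE$. Let $\ZZ$ be the lattice spanned in this space by the normalized unit vectors.
\end{proof}

\begin{proposition}\label{prop:missing}
For every non-universal lattice $\XX$ there is a reflexive lattice $\WW$ with $\WW\not\prec\XX$.
\end{proposition}

\begin{proof}
Let $\EE$ be the tree lattice over all nonempty finite sequences in $\NN$, where $\lambda(t)$ is the length of $t$. If a subtree $\Tt$ has an infinite branch, then $\UU\sub\EE[\Tt]$, and so $\EE[\Tt]\not\prec\XX$ by Lemma~\ref{lem:universal}. Thus the set of trees $\Tt$ with $\EE[\Tt]\prec\XX$, which is analytic by Lemma~\ref{lem:analytic}, consists of well-founded trees. The set of all well-founded trees is not analytic (see \cite[Theorems 14.11 and 27.1]{Kechris}). Hence $\WW=\EE[\Tt]\not\prec\XX$ for some well-founded $\Tt$.

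For $t\in\Tt$, the space $\WW[V_t]$ has a hyperplane equal to the $\ell_2$-sum of the spaces $\WW[V_s]$, where $s$ runs over the immediate successors of $t$ in $\Tt$. By well-founded induction, all these spaces are reflexive. So is $\WW$, which is the $\ell_2$-sum of those corresponding to the minimal nodes.
\end{proof}

\begin{theorem}\label{thm:chain}
Let $\XX_1$ be a nonzero non-universal lattice. There are lattices $\ZZ_n$, $\WW_n$ and $\XX_{n+1}=\WW_n(\ZZ_n)$, $n\in\NN$, such that
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=iii]
\item $\ZZ_n^2\sim\ZZ_n$,
\item $\Bt\sub\ZZ_n$ for every basis $\Bt$ with $\Bt\prec\XX_n(\ell_2)$, and
\item $\WW_n\not\prec\XX_n$.
\end{enumerate}
If $\XX_1$ is reflexive, all these lattices can be chosen reflexive.
\end{theorem}

\begin{proof}
Suppose that $\XX_n$ has been defined and is non-universal (resp., reflexive). So is $\XX_n(\ell_2)$, by Lemma~\ref{lem:universal}. By Lemmas~\ref{lem:transfer} and~\ref{lem:analytic}, Proposition~\ref{prop:amalgam} applies to the family of infinite sets $M$ with $\UU[M]\prec\XX_n(\ell_2)$. Let $\ZZ$ be the lattice it provides and put $\ZZ_n=\ell_2(\ZZ)$. Take $\WW_n$ from Proposition~\ref{prop:missing}. Two applications of Proposition~\ref{prop:sum} show that $\XX_{n+1}$ is non-universal, and it is reflexive in the reflexive case.
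\end{proof}

\section{Rigid sums of lattices}\label{sect:rigid}\noindent
Throughout this section $(\XX_n)_{n=1}^\infty$ is an arbitrary sequence of nonzero lattices over pairwise disjoint sets $\Nt_n$, which we call \emph{layers}, and $\Nt=\bigcup_n\Nt_n$. The \emph{range} of a nonempty finite set $A\subseteq\Nt$ is the smallest interval of $\NN$ containing every $n$ such that $A$ meets $\Nt_n$. We write $A<B$ if the range of $A$ lies to the left of the range of $B$, and we call a sequence of sets \emph{successive} if it is increasing in this sense. The same terms apply to nonzero finitely supported vectors through their supports.

Our goal is a norm for which disjointly supported successive sequences are never equivalent. This is a version, relative to the layers, of the property of Gowers' space called tightness by support in \cite{FR}.

Put $m_1=n_1=4$. For $j\ge2$, put $m_j=m_{j-1}^2$ and $\delta_j=1/\log_2n_{j-1}$, and choose an integer $n_j$ with
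\begin{equation}\label{eq:param}
n_j^{\delta_j}\ge4n_{j-1}m_j^2.
\end{equation}
Then $n_j\ge4m_j^2$ for $j\ge2$, and $\lim_j\log n_j/\log m_j=\infty$.

Let $\mathcal Q$ be the countable set of finitely supported functions on $\Nt$ with nonnegative rational values, acting on vectors in the usual way. Fix a one-to-one map $\sigma$ that assigns a positive even integer to each tuple $(j,g_1,\dots,g_r)$, with $j$ odd, $r\ge0$ and $g_1,\dots,g_r\in\mathcal Q$, in such a way that
\begin{equation}\label{eq:sigma}
m_{\sigma(j,g_1,\dots,g_r)}\ge n_j^2.
\end{equation}
In particular, $\sigma(j,g_1,\dots,g_r)>j$.

Let $\Dt_0$ consist of the functions in $\mathcal Q$ that are supported on a single layer $\Nt_n$ and lie in the unit ball of $\XX_n^*$. Let $(\Dt_j)_{j\ge1}$ be the smallest subsets of $\mathcal Q$ which satisfy the following rules, where $\Dt=\bigcup_{j\ge0}\Dt_j$.
\begin{itemize}[leftmargin=*]
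\item If $j$ is even, $0\le d\le n_j$, and $f_1<\dots<f_d$ belong to $\Dt$, then $m_j^{-1}\sum_rf_r\in\Dt_j$.
\item If $j$ is odd, $g_1<\dots<g_{n_j}$, and $g_r\in\Dt_{\sigma(j,g_1,\dots,g_{r-1})}$ for all $r$, then the restriction of $m_j^{-1}\sum_rg_r$ to any subset of $\Nt$ belongs to $\Dt_j$. We call such a sequence $(g_r)$ \emph{$j$-special}.
\end{itemize}
An induction on the construction shows that each $\Dt_j$ is closed under restrictions, and that the restriction of any $f\in\Dt$ to $\Nt_n$ lies in the unit ball of $\XX_n^*$. Consequently, every $f\in\Dt_j$ with $j\ge1$ has the form
\begin{equation}\label{eq:form}
f=\frac1{m_j}\sum_{r=1}^df_r,\quad d\le n_j,\quad f_1<\dots<f_d\text{ in }\Dt,
\end{equation}
and its values are at most $1/m_j$.

\begin{definition}
The \emph{rigid sum} of $(\XX_n)_{n=1}^\infty$ is the lattice $\KK$ over $\Nt$ obtained by completing the finitely supported vectors under the norm $\norm{x}=\sup_{f\in\Dt}f(\abs{x})$.
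\end{definition}

We have $\KK[\Nt_n]=\XX_n$ isometrically. Also, if $j$ is even, $d\le n_j$ and $x_1<\dots<x_d$, then
\begin{equation}\label{eq:lower}
\Bigl\lVert\sum_{r=1}^dx_r\Bigr\rVert\ge\frac1{m_j}\sum_{r=1}^d\norm{x_r}.
\end{equation}
All the upper estimates we need come from the next lemma. Given vectors $(z_k)$ and an interval $A$ of indices, we write $z_A=\sum_{k\in A}z_k$.

\begin{lemma}\label{lem:flat}
Let $j\ge2$ and $\eta>0$. Let $z_1<\dots<z_{n_j}$ be nonnegative vectors of norm at most one, with sum $z$. Suppose that $f(z_A)\le2+\eta\abs{A}$ for every interval $A$ and every $f\in\Dt_i$ with $i\ge j$. Then
\[
\norm{z}\le n_j\Bigl(\frac1{m_j^2}+\eta\Bigr),
\]
and
\[
f(z)\le n_j\Bigl(\frac1{m_j^2}+\frac\eta{m_i}\Bigr),\quad f\in\Dt_i,\ 1\le i<j.
\]
\end{lemma}

\begin{proof}
Let $\kappa\ge0$ be the least constant such that $\norm{z_A}\le\kappa\abs{A}^{1-\delta_j}+\eta\abs{A}$ for all intervals $A$. Fix a nonempty interval $A$ and $f\in\Dt_i$ with $1\le i<j$, written as in \eqref{eq:form}. Let $A_r$ be the interval of those $k\in A$ for which the range of $z_k$ is contained in the range of $f_r$. If $k\in A\setminus\bigcup_rA_r$ and $f(z_k)\ne0$, then the range of $z_k$ contains an endpoint of the range of some $f_r$. There are at most $2n_i$ such indices $k$. By H\"older's inequality and the bound $n_i^{\delta_j}\le2$,
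\begin{equation}\label{eq:lowweight}
f(z_A)\le2n_i+\frac1{m_i}\sum_r\norm{z_{A_r}}\le\Bigl(2n_{j-1}+\frac\kappa2\Bigr)\abs{A}^{1-\delta_j}+\frac\eta{m_i}\abs{A}.
\end{equation}
If $f\in\Dt_0$ then $f(z_A)\le1$, and the functionals in $\Dt_i$ with $i\ge j$ are covered by the assumption. Hence $\kappa\le2n_{j-1}+\kappa/2$, that is, $\kappa\le4n_{j-1}$. Both conclusions now follow from \eqref{eq:param} and \eqref{eq:lowweight}.
\end{proof}

\begin{lemma}\label{lem:exact}
Every successive sequence $(x_k)_{k=1}^\infty$ of nonnegative vectors has a block sequence $(u_k)_{k=1}^\infty$ of nonnegative vectors, with $1/2\le\norm{u_k}\le1$, which has the following property. If $l\ge2$ and $A$ is an interval with $\abs{A}=n_l$, then $w=m_ln_l^{-1}u_A$ satisfies $\norm{w}\le3$ and
\[
f(w)\le\frac3{m_{\min\{i,l\}}},\quad f\in\Dt_i,\ i\ge1,\ i\ne l.
\]
\end{lemma}

\begin{proof}
Given $N\ge2$, every tail of $(x_k)$ has nonnegative blocks $v_1<\dots<v_N$ of norm at most one whose average $u$ has norm at least $1/2$. Otherwise, by iteration, the sum of $N^d$ normalized terms of that tail would have norm at most $(N/2)^d$. By \eqref{eq:lower} we would get $2^d\le m_j$ whenever $j$ is even and $N^d\le n_j$, which is false for large $j$.

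Let $u$ be such an average, and let $f\in\Dt_i$, with $i\ge1$ and $n_i\le N$, be written as in \eqref{eq:form}. There are at most $N+n_i$ pairs $(r,s)$ such that the ranges of $f_r$ and $v_s$ meet. Hence $f(u)\le2/m_i$.

Starting from $j_1=1$, choose recursively such averages $u_1<u_2<\cdots$ and integers $j_1<j_2<\cdots$, where $u_k$ corresponds to $N=n_{j_k}$ and $m_{j_{k+1}}\ge\norm{u_1+\dots+u_k}_{\ell_1}$. Let $f\in\Dt_i$ with $i\ge1$. If $j_k\ge i$, then $f(u_k)\le2/m_i$. If $k_0$ is the last index with $j_{k_0}<i$, then $f(u_{k_0})\le1$ and $\sum_{k<k_0}f(u_k)\le m_{j_{k_0}}/m_i\le1$. Therefore
\begin{equation}\label{eq:ris}
f(u_A)\le2+\frac{2\abs{A}}{m_i}\quad\text{for every interval }A.
\end{equation}
Lemma~\ref{lem:flat}, with $j=l$ and $\eta=2/m_l$, gives the bound for $\norm{w}$ and the bound for $i<l$. If $i>l$, then \eqref{eq:ris} gives $f(w)\le2m_l/n_l+2m_l/m_i\le3/m_l$.
\end{proof}

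\begin{theorem}\label{thm:rigid}
Let $A_k$ and $B_k$, $k\in\NN$, be finite subsets of $\Nt$ such that $A_k\cap B_k=\emptyset$ and $(A_k\cup B_k)_{k=1}^\infty$ is successive. If $x_k\in\KK[A_k]$ and $y_k\in\KK[B_k]$ are nonzero, then $(x_k)$ and $(y_k)$ are not equivalent.
\end{theorem}

\begin{proof}
We may assume that all the vectors are nonnegative. Suppose that $x_k\mapsto y_k$ defines a bounded operator $T$ with $\norm{Tx}\ge c\norm{x}$ for some $c>0$. Let $(u_k)$ be the block sequence of $(x_k)$ given by Lemma~\ref{lem:exact}. Pick $h_k\in\Dt$, supported on the support of $Tu_k$, with $h_k(Tu_k)\ge c/3$. The functionals $h_k$ are successive and vanish on every $x_i$.

Fix an odd $j\ge3$. For $s=1,\dots,n_j$ define recursively $l_s=\sigma(j,g_1,\dots,g_{s-1})$, an interval $E_s$ of $n_{l_s}$ integers lying to the right of the previous ones, and
\[
g_s=\frac1{m_{l_s}}\sum_{k\in E_s}h_k,\qquad z_s=\frac{m_{l_s}}{3n_{l_s}}\sum_{k\in E_s}u_k.
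\]
The sequence $(g_s)$ is $j$-special and $g_s(Tz_s)\ge c/9$. So $z=\sum_sz_s$ satisfies
\begin{equation}\label{eq:big}
\norm{Tz}\ge\frac{c\,n_j}{9m_j}.
\end{equation}

We claim that $(z_s)$ satisfies the assumptions of Lemma~\ref{lem:flat} with $\eta=1/m_{j+1}=m_j^{-2}$. By Lemma~\ref{lem:exact}, $\norm{z_s}\le1$. The integers $l_s$ are distinct and larger than $j$. Hence, if $f\in\Dt_i$ with $i>j$, then $f(z_s)\le\eta$ for all $s$ with at most one exception.

Now let $f\in\Dt_j$. Then $f\le m_j^{-1}\sum_rg_r'$ for some $j$-special sequence $(g_r')$. Put $l_r'=\sigma(j,g_1',\dots,g_{r-1}')$ and consider the $n_j^2$ numbers $g_r'(z_s)$. If $l_r'\ne l_s$, then $g_r'(z_s)\le n_j^{-2}$ by Lemma~\ref{lem:exact} and \eqref{eq:sigma}. If $l_r'=l_s$, then, since $\sigma$ is one-to-one, $r=s$ and the two special sequences agree before the $s$-th term. In this case either $g_s'=g_s$, and then $g_s'(z_s)=0$, or $s$ is the first index at which the sequences differ, and then $g_s'(z_s)\le1$. Altogether $f(z)\le2/m_j$, and the claim follows.

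Lemma~\ref{lem:flat} gives $\norm{z}\le2n_j/m_j^2$. Comparing with \eqref{eq:big}, we obtain $\norm{T}\ge c\,m_j/18$ for every odd $j\ge3$, which is absurd.
\end{proof}

\begin{proposition}\label{prop:reflexive}
The rigid sum of a sequence of reflexive lattices is reflexive.
\end{proposition}

\begin{proof}
Otherwise, by James' theorem \cite{James}, $\KK$ has a subspace isomorphic to $c_0$ or $\ell_1$. The projection onto finitely many layers has reflexive range, so it is not an isomorphism on this subspace. The gliding hump technique then yields a normalized successive sequence equivalent to the unit vector basis of $c_0$ or $\ell_1$, and we may take it nonnegative. The first possibility contradicts \eqref{eq:lower}. The second contradicts Lemma~\ref{lem:exact}, which provides semi-normalized blocks with $\norm{u_A}\le3\abs{A}/m_l$ whenever $\abs{A}=n_l$.
\end{proof}

\section{Uniqueness of unconditional basis of the absorbing spaces}\label{sect:main}\noindent
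Fix a nonzero non-universal lattice $\XX_1$, and let $\XX_n$, $\ZZ_n$ and $\WW_n$ be as in Theorem~\ref{thm:chain}. Let $\KK$ be the rigid sum of $(\XX_n)_{n=1}^\infty$. We shall prove that
\[
\YY=\KK(\ell_2)
\]
has a unique unconditional basis. Denote its unit vector basis by $\Yt=(e_{t,l})_{t\in\Nt,\,l\in\NN}$. For $A\subseteq\Nt$ put $\Yt[A]=(e_{t,l})_{t\in A,\,l\in\NN}$, and let $\Rt_n=\bigcup_{m>n}\Nt_m$.

Note that Theorem~\ref{thm:rigid} also holds for nonzero vectors $x_k\in P_{A_k}(\YY)$ and $y_k\in P_{B_k}(\YY)$. To see this, replace each vector $x$ with $(\norm{P_tx})_{t\in\Nt}\in\KK$.

\begin{definition}
A basis $\Bt$ is \emph{small} if $\Bt\sub\XX_n$ for some $n\in\NN$.
\end{definition}

\begin{lemma}\label{lem:small}
Small bases have the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=iii]
\item The direct sum of two small bases is small.
\item $\Yt[\Nt\setminus\Rt_n]$ is small for every $n$.
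\item If $\Ct$ is small and $\Bt\prec[\Ct]$, then $\Bt$ is small.
\item If $\Yt[A]$ and $\Ct$ are small, then $\Yt[\Nt\setminus A]\oplus\Ct\sim\Yt[\Nt\setminus A]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:chain},
\[
\XX_n\sub\XX_n(\ell_2)\sub\ZZ_n\sim\ZZ_n^2\sub\XX_{n+1},
\]
which gives (i) and (ii). If $\Ct\sub\XX_n$ and $\Bt\prec[\Ct]$, then $\Bt\prec\XX_n(\ell_2)$, whence $\Bt\sub\ZZ_n$. This proves (iii).

To prove (iv), choose $n$ with $\Yt[A]\sub\XX_n$ and $\Ct\sub\XX_n$. Since $\WW_n\not\prec\XX_n$, we have $\WW_n\not\sub\KK[A]$. Lemma~\ref{lem:split}, applied to the layer $\XX_{n+1}=\WW_n(\ZZ_n)$, gives $\ZZ_n\sub\KK[\Nt\setminus A]$. So $\Ct\sub\ZZ_n\sub\Yt[\Nt\setminus A]$, and Lemma~\ref{lem:absorb} applies.
\end{proof}

From now on, $\Vt=(v_k)_{k=1}^\infty$ is an arbitrary basis of $\YY$. For $k\in\NN$, $A\subseteq\Nt$ and $(t,l)\in\Nt\times\NN$ we put
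\[
\gamma_k(A)=v_k^*(P_Av_k),\qquad c_k(t,l)=v_k^*(e_{t,l})\,e_{t,l}^*(v_k).
\]
Each $\gamma_k$ is a scalar measure on $\Nt$ with $\gamma_k(\Nt)=1$, and we denote its variation by $\abs{\gamma_k}$. The numbers $c_k(t,l)$ are uniformly bounded, and $\sum_kc_k(t,l)=1$, the series being absolutely convergent. The rigidity of $\KK$ enters only through the next lemma.

\begin{lemma}\label{lem:concentration}
Let $\delta>0$. The following hold for all sufficiently large $n$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\min\{\abs{\gamma_k}(A),\abs{\gamma_k}(B)\}\le\delta$ for all $k$ and all disjoint $A,B\subseteq\Rt_n$.
\item $\sum_k\abs{c_k(t,l)}\,\abs{\gamma_k(\Rt_n\setminus\{t\})}\le\delta$ for all $t\in\Rt_n$ and $l\in\NN$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use in both parts that $\lim_n\abs{\gamma_k}(\Rt_n)=0$ for each fixed $k$.

Suppose that (a) fails for infinitely many $n$. Then there are distinct integers $k_i$ and finite sets $A_i$ and $B_i$, with $A_i\cap B_i=\emptyset$ and $(A_i\cup B_i)$ successive, such that $\abs{\gamma_{k_i}}(A_i)>\delta$ and $\abs{\gamma_{k_i}}(B_i)>\delta$. Put $x_i=P_{A_i}v_{k_i}$. By Lemma~\ref{lem:diag}, the map $v_{k_i}\mapsto x_i$ is bounded. Let $D$ be a unimodular multiplier of $\Yt$, constant on each summand, such that $v_{k_i}^*(Dx_i)=\abs{\gamma_{k_i}}(A_i)$ for all $i$. The operator $\sum_iS_{\{k_i\}}[\Vt]\,D\,P_{A_i}$ is bounded by Lemma~\ref{lem:diag}, and it maps $x_i$ to $\abs{\gamma_{k_i}}(A_i)v_{k_i}$. Hence $(x_i)$ is equivalent to $(v_{k_i})$. For the same reason so is $(P_{B_i}v_{k_i})$, and this contradicts Theorem~\ref{thm:rigid}.

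Suppose that (b) fails for infinitely many $n$. Any fixed finite set of indices $k$ contributes less than $\delta/2$ to the sum when $n$ is large. So there are pairwise disjoint finite sets $F_i\subseteq\NN$, pairs $(t_i,l_i)$, and finite sets $B_i\not\ni t_i$ such that $(\{t_i\}\cup B_i)$ is successive and
\[
\sum_{k\in F_i}\abs{c_k(t_i,l_i)\,\gamma_k(B_i)}>\frac\delta2,\quad i\in\NN.
\]
Write $e_i=e_{t_i,l_i}$ and $\Pi_i=S_{F_i}[\Vt]$. Given unimodular scalars $\omega=(\omega_k)_{k\in F_i}$, let $M_\omega$ be the corresponding multiplier of $\Vt$, supported on $F_i$. Averaging over $\varepsilon\in\{-1,1\}^{F_i}$, we get
\[
\Ave_\varepsilon\,e_i^*(M_{\omega\varepsilon}P_{B_i}M_\varepsilon e_i)=\sum_{k\in F_i}\omega_k\,c_k(t_i,l_i)\,\gamma_k(B_i).
\]
Since the sets $F_i$ are disjoint, there are therefore unimodular multipliers $M$ and $M'$ of $\Vt$ such that the vectors $y_i=P_{B_i}\Pi_iMe_i$ satisfy
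\[
\abs{e_i^*(M'\Pi_iy_i)}>\frac\delta2,\quad i\in\NN.
\]
By Lemma~\ref{lem:diag}, the following four operators are bounded:
\begin{align*}
T_1&=\sum_i\Pi_iMP_{t_i},& T_2&=\sum_iP_{B_i}T_1P_{t_i},\\
T_3&=\sum_i\Pi_iP_{B_i},& T_4&=\sum_iS_{\{(t_i,l_i)\}}[\Yt]\,M'T_3P_{B_i}.
\end{align*}
We have $T_2e_i=y_i$ and $T_4y_i=e_i^*(M'\Pi_iy_i)e_i$. Thus $(y_i)$ is equivalent to $(e_i)$, which again contradicts Theorem~\ref{thm:rigid}.
\end{proof}

Our last lemma is an instance of the lattification technique from \cite{BCLT} (see also \cite{AA,CasKal}).

\begin{lemma}\label{lem:lattification}
Let $(F_t)_{t\in\Nt}$ be pairwise disjoint subsets of $\NN$ with union $F$. Suppose that $\abs{\gamma_k(\{t\})}\ge1/2$ whenever $k\in F_t$. Then $\Vt_F$ is equivalent to the unit vector basis of $(\bigoplus_{t\in\Nt}\ell_2(F_t))_\KK$.
\end{lemma}

\begin{proof}
For $k\in F_t$ put $\xi_k=P_tv_k$ and $\xi_k^*=v_k^*\circ P_t$. Both families are bounded and $\abs{\xi_k^*(\xi_k)}\ge1/2$, so both are semi-normalized. By Lemma~\ref{lem:diag}, the operators
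\[
T=\sum_tP_tS_{F_t}[\Vt]\quad\text{and}\quad R=\sum_tS_{F_t}[\Vt]P_t
\]
are bounded. They satisfy $Tv_k=\xi_k$ and $R^*v_k^*=\xi_k^*$.

For a finitely supported family $a=(a_k)_{k\in F}$, put $\tilde a(t)=(\sum_{k\in F_t}\abs{a_k}^2)^{1/2}$. By unconditionality, convexity of the norm of $\KK$, and the Kahane--Khintchine inequality in $\ell_2$,
\[
\Bigl\lVert\sum_ka_kv_k\Bigr\rVert\gtrsim\Ave_\varepsilon\Bigl\lVert\sum_k\varepsilon_ka_k\xi_k\Bigr\rVert\ge\Bigl\lVert\Bigl(\Ave_\varepsilon\Bigl\lVert\sum_{k\in F_t}\varepsilon_ka_k\xi_k\Bigr\rVert\Bigr)_t\Bigr\rVert_\KK\gtrsim\norm{\tilde a}_\KK,
\]
with constants independent of $a$. The same argument with $R^*$ gives $\lVert\sum_kb_kv_k^*\rVert\gtrsim\lVert\tilde b\rVert_{\KK^*}$ for every finitely supported family $b=(b_k)_{k\in F}$.

Given $a$, take a functional $\phi$ of norm one that norms $\sum_ka_kv_k$. Put $b_k=\phi(v_k)$ on the support of $a$ and $b_k=0$ elsewhere. Then $\lVert\sum_kb_kv_k^*\rVert\lesssim1$, and so
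\[
\Bigl\lVert\sum_ka_kv_k\Bigr\rVert=\sum_ka_kb_k\le\norm{\tilde a}_\KK\lVert\tilde b\rVert_{\KK^*}\lesssim\norm{\tilde a}_\KK.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:unique}
The space $\YY$ has a unique unconditional basis.
\end{theorem}

\begin{proof}
We show that $\Vt\sim\Yt$. Fix $n$ for which both parts of Lemma~\ref{lem:concentration} hold with $\delta=1/10$, and put
\[
G=\{k\in\NN\colon\abs{\gamma_k(\Nt\setminus\Rt_n)}\ge1/10\}.
\]
By definition, $\Vt_G\prec P_{\Nt\setminus\Rt_n}(\YY)$. So $\Vt_G$ is small by Lemma~\ref{lem:small}.

Let $k\notin G$, so that $\abs{\gamma_k(\Rt_n)}>9/10$. Some point of $\Rt_n$ has $\abs{\gamma_k}$-measure larger than $1/10$. Indeed, otherwise there would be a subset of $\Rt_n$ with measure in $(1/10,2/10]$, and this set and its complement in $\Rt_n$ would violate Lemma~\ref{lem:concentration}(a). Call that point $t(k)$. Lemma~\ref{lem:concentration}(a) gives $\abs{\gamma_k}(\Rt_n\setminus\{t(k)\})\le1/10$. Consequently,
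\begin{equation}\label{eq:peak}
\abs{\gamma_k(\{t(k)\})}\ge\frac45,\qquad\abs{\gamma_k(\Rt_n\setminus\{t\})}\ge\frac45\quad\text{for }t\ne t(k).
\end{equation}
Define
\[
F_t=\{k\notin G\colon t(k)=t\},\qquad A=\{t\in\Nt\colon F_t\text{ is finite}\}.
\]

We claim that $\Yt[A]$ is small. Let $t\in A\cap\Rt_n$. By \eqref{eq:peak} and Lemma~\ref{lem:concentration}(b),
\[
\sum_{k\notin G\cup F_t}\abs{c_k(t,l)}\le\frac18,\quad l\in\NN.
\]
Since $F_t$ is finite and $\lim_le_{t,l}^*(v_k)=0$ for each $k$, we have $\lim_l\sum_{k\in F_t}c_k(t,l)=0$. As $\sum_kc_k(t,l)=1$, there is $l(t)$ such that
\[
\abs{e_{t,l}^*(S_G[\Vt]e_{t,l})}=\Bigl\lvert\sum_{k\in G}c_k(t,l)\Bigr\rvert\ge\frac12,\quad l\ge l(t).
\]
Thus the basis formed by the vectors $e_{t,l}$ with $t\in A\cap\Rt_n$ and $l\ge l(t)$ factors diagonally through $[\Vt_G]$. This basis is permutatively equivalent to $\Yt[A\cap\Rt_n]$. The claim now follows from Lemma~\ref{lem:small}(i)--(iii).

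By \eqref{eq:peak} and Lemma~\ref{lem:lattification}, $\Vt_{\NN\setminus G}$ is equivalent to the unit vector basis of $(\bigoplus_t\ell_2(F_t))_\KK$. The summands with $t\notin A$ are infinite-dimensional, so together they give a copy of $\Yt[\Nt\setminus A]$. The remaining summands give a basis $\Ct\sub\Yt[A]$, which is small. Two applications of Lemma~\ref{lem:small}(iv) yield
\[
\Vt\sim\Yt[\Nt\setminus A]\oplus(\Ct\oplus\Vt_G)\sim\Yt[\Nt\setminus A]\sim\Yt[\Nt\setminus A]\oplus\Yt[A]\sim\Yt.\qedhere
\]
\end{proof}This gives a positive answer to Question~\ref{qt:main}.

\begin{theorem}\label{thm:main}
Let $\XX$ be a Banach space with a semi-normalized unconditional basis $\Bt$. The following are equivalent.
\begin{enumerate}[label=(\roman*),leftmargin=*,widest=iii]
\item $\XX$ is isomorphic to a complemented subspace of a Banach space with a unique unconditional basis.
\item $\XX$ is not isomorphic to Pe{\l}czy\'nski's universal space.
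\item There is a Banach space $\YY$ with a unique unconditional basis $\Yt$ such that $\Bt\sub\Yt$ and $\Yt^2\sim\Yt$.
\end{enumerate}
If $\XX$ is reflexive, these conditions hold and $\YY$ can be chosen reflexive.
\end{theorem}

\begin{proof}
Clearly (iii) implies (i), and (i) implies (ii) by Proposition~\ref{prop:necessary}. Assume (ii). We may suppose that $\XX$ is a nonzero lattice with unit vector basis $\Bt$, and this lattice is non-universal. Carry out the construction above with $\XX_1=\XX$. The space $\YY=\KK(\ell_2)$ has a unique unconditional basis by Theorem~\ref{thm:unique}. We have $\Bt\sub\KK\sub\Yt$, and $\Yt^2\sim\Yt$ because $\ell_2^2\sim\ell_2$ as bases. If $\XX$ is reflexive, we choose the lattices $\XX_n$ reflexive, and then $\YY$ is reflexive by Proposition~\ref{prop:reflexive}.
\end{proof}

We close the section with three consequences.

\begin{corollary}\label{cor:super}
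There is a reflexive space with a unique unconditional basis that contains a complemented copy of every superreflexive space with an unconditional basis. In particular, it contains complemented copies of $\ell_p$ and $L_p[0,1]$ for all $1<p<\infty$.
\end{corollary}

\begin{proof}
Let $\mathfrak A$ be the family of infinite sets $M$ such that $\UU[M]$ satisfies an upper $r$-estimate and a lower $s$-estimate for some $1<r\le s<\infty$. This family is Borel, because each estimate with a prescribed constant is a closed condition on $M$. The corresponding spaces are reflexive, and they include, up to isomorphism, all infinite-dimensional superreflexive spaces with an unconditional basis (see \cite[Section 1.f]{LT2}). Apply Proposition~\ref{prop:amalgam} and then Theorem~\ref{thm:main}.
\end{proof}

For spreading models not even the universal space is an obstruction, so that \cite[Problem 11.6]{BCLT} admits no restricted version.

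\begin{corollary}\label{cor:spreading}
There is a Banach space $\YY\simeq\YY^2$ with a unique unconditional basis such that every subsymmetric basis is equivalent to the spreading model of a weakly null sequence in $\YY$.
\end{corollary}

\begin{proof}
Let $\XX$ be the lattice over $\NN$ with norm
\[
\norm{x}=\sup\{\norm{S_Ax}_\UU\colon\abs{A}\le\min A\}.
\]
The functionals in the unit ball of $\UU^*$ supported on such sets $A$ form a weak* compact norming subset of $\XX^*$, and each of them is finitely supported. Hence bounded coordinatewise null sequences in $\XX$ are weakly null. In particular, $\XX$ does not contain $\ell_1$, so Theorem~\ref{thm:main} applies to it.

A subsymmetric basis $\Bt$ is equivalent to the unit vector basis of $\UU[M]$ for some $M$. The unit vectors of $\XX$ indexed by $M$ are weakly null, and any $d$ of them with indices at least $d$ are uniformly equivalent to the first $d$ vectors of $\Bt$. So they have a subsequence whose spreading model is equivalent to $\Bt$.
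\end{proof}

The infinite subsets $M$ of $\NN$ parametrize, through $M\mapsto\UU[M]$, all infinite-dimensional spaces with an unconditional basis. Our last result rules out any Borel criterion for uniqueness, and also any list of the spaces with this property that depends in a Borel way on a parameter in a Polish space.

\begin{corollary}\label{cor:nonanalytic}
The family $\mathfrak Q$ of infinite sets $M\subseteq\NN$ such that $\UU[M]$ has a unique unconditional basis is not analytic. Neither is the family of those $M\in\mathfrak Q$ for which $\UU[M]$ is reflexive.
\end{corollary}

\begin{proof}
Suppose that one of the two families is analytic. By Propositions~\ref{prop:necessary} and~\ref{prop:amalgam}, there is a non-universal lattice $\ZZ$ such that $\Yt\sub\ZZ$ whenever $\Yt$ is the unique unconditional basis of an infinite-dimensional reflexive space. By Theorem~\ref{thm:main}, $\WW\sub\ZZ$ for every reflexive lattice $\WW$. This contradicts Proposition~\ref{prop:missing}.
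\end{proof}

\section{Open Questions}\label{sect:open}\noindent
Theorem~\ref{thm:main} assumes that $\XX$ has an unconditional basis. A positive answer to the following question would allow us to replace this assumption with the necessary condition $\XX\trianglelefteq\UU$.

\begin{question}
Is every non-universal complemented subspace of $\UU$ complemented in a non-universal space with an unconditional basis?
\end{question}

The spaces we construct are never superreflexive, since \eqref{eq:lower} is incompatible with an upper $r$-estimate for any $r>1$.

\begin{question}
Is every superreflexive space with an unconditional basis complemented in a superreflexive space with a unique unconditional basis?
\end{question}

Counting quantifiers shows that the family $\mathfrak Q$ of Corollary~\ref{cor:nonanalytic} is $\mathbf{\Pi}^1_2$. We have not determined its exact complexity.

\begin{question}
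Is $\mathfrak Q$ coanalytic? Is it, on the contrary, $\mathbf{\Pi}^1_2$-complete?
\end{question}

\end{document}
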